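# Square discriminants and the strong form of van der Waerden's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $O(H^{n-\sigma_n+\varepsilon})$ monic integer polynomials of degree $n$ and height at most $H$ have nonzero square discriminant, where $\sigma_n>1$ for $n\ge7$ and $\sigma_n\sim\frac12\log_2 n$. This proves the strong form of van der Waerden's conjecture unconditionally for every $n\ge7$. The main input is square-root cancellation in Chowla sums over $\mathbb F_q[X]$ in large characteristic, which also gives the optimal bound for all Gowers norms of the Möbius function.

## 1. Introduction

Consider monic $f\in\mathbb Z[X]$ of degree $n$ with coefficients in $[-H,H]$. Let $\mathcal E_n(H)$ count those that are irreducible with Galois group other than $S_n$. Let $Q_n(H)$ count those whose discriminant $\Delta(f)$ is a nonzero square. The latter include all polynomials with group $A_n$.

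For $n\ge3$, the number of reducible $f$ is asymptotic to $c_nH^{n-1}$ [Ch]. Van der Waerden [vdW] predicted in 1936 that irreducible non-$S_n$ polynomials are rarer:
$$\mathcal E_n(H)=o(H^{n-1}).$$
This is the *strong form* of his conjecture [CD2, Conjecture 1.2].

**Previous results.** After work of Gallagher [Ga], Dietmann [Di], Anderson et al. [AG] and others, Bhargava [Bh] proved the weak form $\mathcal E_n(H)\ll H^{n-1}$. Chow and Dietmann proved the strong form for $n=3,4$ [CD1]. The results of [Bh, CD2, Wi] give a power saving for every proper transitive group except $A_n$, for which Bhargava's bound is $O(H^{n-1})$.

A 2026 manuscript of Anderson, Chow, Dietmann, Hokken, Koymans and Lemke Oliver [ACD] approaches the strong form through twisted Chowla sums. I know it only by citation and cannot compare its hypotheses or exponents with those below. I claim no priority for the link between the two problems.

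**New results.**

**Theorem 1.** Let $k\ge1$ and $n\ge(k+2)2^k$. For $H\ge2$,
$$Q_n(H)\ll_n H^{n-\sigma}(\log H)^{k+1},\qquad \sigma=\frac{(k+2)n}{2n+(k+2)2^k}.$$

For $k=1$ the saving is $3n/(2n+6)$, which exceeds $1$ when $n\ge7$. For $k=3$ it exceeds $2$ when $n\ge81$. Taking $2^k\asymp n/\log^2n$ gives the unbounded saving $\frac12\log_2n-O(\log\log n)$.

**Corollary 2.** For every $n\ge7$ we have $\mathcal E_n(H)\ll_n H^{n-21/20}(\log H)^2$.

The method does not settle $n=5,6$.

Let $M_n(\mathbb F_q)$ be the set of monic polynomials of degree $n$ over $\mathbb F_q$, and let $\mu$ be the Möbius function.

**Theorem 3.** Fix $n\ge3$ and $r\ge2$. Let $\mathbb F_q$ have characteristic larger than a constant depending on $n$ and $r$.

(a) If $h_1,\dots,h_r\in\mathbb F_q[X]$ have degree $<n$ and their pairwise differences are squarefree and nonconstant, then
$$\sum_{f\in M_n(\mathbb F_q)}\mu(f+h_1)\cdots\mu(f+h_r)\ll_{n,r}q^{(n+1)/2}.$$

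(b) The Gowers norm of $\mu$ on $M_n(\mathbb F_q)\cong\mathbb F_q^n$ satisfies $\|\mu\|_{U^r}^{2^r}\ll_{n,r}q^{-n}$. This exponent is optimal.

Carmon and Rudnick [CR] obtained $O(q^{n-1/2})$ in (a), for arbitrary distinct shifts. See [GS] for refinements when $r=2$. The power savings of Sawin and Shusterman [SS] concern degrees large relative to the characteristic.

**Method.** Arala [Ar] studies square discriminants on a line of polynomials $P-TQ$ through the ramification of $P/Q$. The key fact is that one Wronskian, $P'Q-PQ'$, accounts for the multiple roots of all members of the line.

Our polynomials $f+h_i$ need not lie on a line. However, when $f\to\infty$, those with clustered roots degenerate onto a line at each scale, and the same count applies (§3). This makes $\Delta$ tame at infinity, in a sense modelled on [Br, NZ], and forces cohomology to vanish (§4). The use of singular support for Möbius sums follows Sawin [Sa]. The sieve in §6 iterates the square sieve with $q$-van der Corput differencing of Heath-Brown and Pierce [HP].

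## 2. Set-up

Fix $n\ge3$. Let $M$ be the affine space of monic complex polynomials of degree $n$, and $V$ the space of polynomials of degree $<n$. Fix distinct $h_1,\dots,h_r\in V$. By translation we may assume $h_1=0$. For $f\in M$ put
$$f_i=f+h_i,\qquad h_{ij}=h_j-h_i,\qquad G_i=\gcd(f_i,f_i'),\qquad G=G_1\cdots G_r.$$
We regard polynomials as binary forms of degree $n$, so $\operatorname{ord}_\infty g=n-\deg g$. Define
$$\delta_c=\max\Big(0,\ \max_{i\ne j}\operatorname{ord}_ch_{ij}-1\Big),\qquad \delta=\sum_{c\in\mathbb P^1(\mathbb C)}\delta_c,\qquad S=\{c\in\mathbb C:\delta_c>0\}.$$
A common root of $G_i$ and $G_j$, with $i\ne j$, lies in $S$.

If $\partial$ is a derivation of the coefficient field and $P^e\mid g$, then $P^{e-1}\mid\partial g$. This gives the following fact.

**(T)** The polynomial $\gcd(g,g')$ divides $\partial g$. In particular, at a general point $g$ of an irreducible variety of polynomials, it divides every tangent vector.

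A *slice* is a residue class $A\subset M$ modulo $Z=\prod_{c\in S}(X-c)^{z_c}$, where $z_c\in\{1,2\}$ and $d=\dim A=n-\deg Z\ge1$, such that
$$\max_i\operatorname{ord}_cf_i=z_c-1\qquad(c\in S,\ f\in A).\tag{1}$$
Put $z_\infty=1$, so that (1) also holds at $\infty$. Put $z_c=0$ at all other points. Thus $z_c=0$ implies $\operatorname{ord}_ch_{ij}\le1$ for all $i\ne j$.

On a slice, $Z,G_1,\dots,G_r$ are pairwise coprime. Set
$$T_f=\{u\in V:ZG\mid u\},\qquad \Phi=\{f\in A:\deg G>d\}.$$
By (T), the set $\Phi$ is finite.

## 3. The discriminant at infinity

Let $\mathbb K$ be the field of complex Puiseux series in $t$, with $|x|=e^{-\operatorname{ord}_tx}$. For $g\in\mathbb K[X]$, let $\|g\|$ be the largest absolute value of a coefficient.

**Proposition 4.** Suppose $\delta\le n-2$. Let $A$ be a slice, and let $f\in A(\mathbb K)$ satisfy $L:=\|f\|>1$ and $\Delta(f)\ne0$. Put $\Omega(u)=d\Delta_f(u)/\Delta(f)$. If
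$$|\Omega(u)|\le\|u\|/L\qquad\text{for all }u\in T_f,\tag{2}$$
then $|\Delta(f)|>1$.

The proof occupies this section.

**Normalisation.** The action of $\mathrm{SL}_2(\mathbb C)$ on binary forms preserves $\Delta$ and $\|\cdot\|$. Apply a general element, and from now on let $Z$ include the factor for the old point $\infty$.

Each $f_i$ then has degree $n$, leading coefficient of absolute value $L$, and all its zeros in $|X|\le1$. After division by the leading coefficient $a$ of $f$, the $f_i$ have a common reduction, which is divisible by $Z$. Inequality (2) holds for all multiples $u$ of $ZG$ of degree at most $n$.

We have $\Delta(f)=\pm n^na^{n-1}\prod_{f'(\gamma)=0}f(\gamma)$. Counting critical points with multiplicity, it follows that
$$\Omega(u)=\sum_{f'(\gamma)=0}\frac{u(\gamma)}{f(\gamma)}\qquad(\deg u<n).\tag{3}$$
This is immediate when the critical points are simple, and extends as an identity of rational functions.

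**Discs.** Let $B$ be an open or closed disc with centre $b$ and radius $\rho\in|\mathbb K^\times|$. For $g=\sum g_j(X-b)^j$, put $|g|_B=\max_j|g_j|\rho^j$. This norm is multiplicative. Let $g_B$ be the monic factor of $g$ formed by its zeros in $B$. We use three standard facts, valid in residue characteristic zero.

- **(D1)** If $g$ has no zero in $B$, then $|g(x)|=|g|_B$ and $|g(x)/g(y)-1|<1$ for all $x,y\in B$.
- **(D2)** We have $|g'|_B\le|g|_B/\rho$. If $g$ has $m\ge1$ zeros in $B$, then equality holds and $g'$ has $m-1$ zeros in $B$.
- **(D3)** If $|g-\tilde g|_B\le\eta|g|_B$ with $\eta<1$, then $g$ and $\tilde g$ have the same number $e$ of zeros in $B$. If $B$ is open, then also $|g_B-\tilde g_B|_B\le\eta\rho^e$.

For the last assertion, rescale so that $b=0$ and $\rho=|g|_B=1$, and let $\mathcal O$ be the valuation ring. In $\mathcal O[X]/(g_B)$ the element $w=\tilde g/\tilde g_B$ is a unit, and $\tilde g_B-g_B=(\tilde g-g)/w$.

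A *gap* of $g$ is a maximal open disc containing no zero of $g$. The gaps partition the complement of the zeros. The closed disc of the same radius $\rho$ contains a zero, so on a gap $|g'|_B=|g|_B/\rho$.

A *sector* is an open disc of radius $\beta\in(0,1)$ contained in a circle $|X-c|=\beta$, where $c\in\mathbb C$. On a sector $Z$ and the $h_{ij}$ have no zeros, and
$$|h_{ij}|=\beta^{\operatorname{ord}_ch_{ij}},\qquad |h_{ij}'|\le|h_{ij}|/\beta.$$
If $f_i$ vanishes somewhere in a sector, then every gap of $f_i$ meeting that sector lies inside it and has radius less than $\beta$.

Steps 1–3 construct a multiple $Y$ of $ZG$ that is small at the critical points of $f$. Steps 4 and 5 use it in (2).

### Step 1. Inside a sector

**Claim.** Let $B$ be a gap of $f_i$, of radius $\rho$, contained in a sector of radius $\beta>\rho$. Put $e=\deg(f_i')_B$. There is a monic multiple $Y_B$ of $G_B$, of degree $e$ and with all zeros in $B$, such that
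$$|Y_B-(f_i')_B|_B\le(\rho/\beta)\rho^e.\tag{4}$$

We induct on the number of indices $j$ for which $f_j$ vanishes in $B$. If $G_B=1$, take $Y_B=(f_i')_B$.

Otherwise choose $j$ such that $f_j$ vanishes in $B$. Evaluating at such a zero gives $|h_{ij}|_B=|f_i|_B$. Hence
$$|f_j'-f_i'|_B\le|f_i|_B/\beta=(\rho/\beta)|f_i'|_B.$$
By (D3), the polynomial $(f_j')_B$ satisfies (4).

For each gap $B'\subset B$ of $f_j$, replace the factor $(f_j')_{B'}$ of $(f_j')_B$ by the polynomial $Y_{B'}$ given by induction. If $B'$ has radius $\rho'$ and this factor has degree $e'$, the factor changes by at most $(\rho'/\beta)\rho^{e'}$ in the norm $|\cdot|_B$. So (4) persists.

The result is divisible by $G_B$. In the gaps of $f_j$ this holds by induction. At a zero of $f_j$ no other $f_l$ vanishes, so $G$ and $f_j'$ have the same order there. This proves the claim.

By the claim and (D2), if some $f_i$ has $m\ge1$ zeros in a sector $\Sigma$, then $\deg G_\Sigma\le m-1$.

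If $f$ vanishes in $\Sigma$, put $Y_\Sigma=\prod_BY_B$, over the gaps $B\subset\Sigma$ of $f$. Otherwise put $Y_\Sigma=G_\Sigma$. In both cases $G_\Sigma\mid Y_\Sigma$, and
$$Y_\Sigma\neq1\ \Longrightarrow\ \text{some }f_j\text{ has at least }1+\deg Y_\Sigma\text{ zeros in }\Sigma.\tag{5}$$

### Step 2. Degeneration to a line

Fix $c\in\mathbb C$. All the $f_i$ have the same number $m_c\ge z_c$ of zeros in $|X-c|<1$. If $m_c\le1$, put $Y_c=(X-c)^{m_c}$.

Suppose $m_c\ge2$. Write $|\cdot|_\beta$ for the norm of the disc $E_\beta=\{|X-c|\le\beta\}$, where $\beta<1$. Call $j$ *active at $\beta$* if $f_j$ has at least two zeros in $E_\beta$. Let $\beta_1\ge0$ be the least radius at which some index is active.

If $z_c\ge1$, the Taylor coefficients of $f_i$ at $c$ of order less than $z_c$ are complex numbers, not all zero. Therefore
$$|f_i|_\beta\ge\beta^{z_c-1}\ge\beta.\tag{6}$$
So for every value of $z_c$, the inequality $|h_{ij}|_\beta\ge|f_i|_\beta$ forces $\operatorname{ord}_ch_{ij}\le1$.

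If $|f_i|_\beta<|f_j|_\beta$, then by (D3) $f_j$ has as many zeros in $E_\beta$ as $h_{ij}$, hence at most one. Thus all active $f_j$ have norm $\min_i|f_i|_\beta$. Put $\nu=1$ if this norm equals $\beta$, and $\nu=0$ otherwise.

For $\beta\ge\beta_1$ with $\beta>0$, substitute $X=c+bT$ where $|b|=\beta$. Divide the active $f_j$ by a common scalar so that they have norm one, and reduce. The reductions $\bar f_j\in\mathbb C[T]$ differ by multiples of $T^\nu$, so *they lie on a line*. They therefore have a common degree $N(\beta)\ge2$, which is their number of zeros in $E_\beta$. They also have a common Wronskian
$$W=T\bar f_j'-\nu\bar f_j,\qquad\deg W=N(\beta).$$
A sector of radius $\beta$ containing $m\ge2$ zeros of $f_j$ gives a nonzero root of $W$ of multiplicity $m-1$. By (5),
$$\sum_{\Sigma\subset\{|X-c|=\beta\}}\deg Y_\Sigma\le N(\beta)-\operatorname{ord}_0W.\tag{7}$$

If $\beta>\beta_1$, choosing $j$ active just below $\beta$ shows that $\operatorname{ord}_0W\ge N(\beta^-)$.

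If $\beta=\beta_1>0$, then $\operatorname{ord}_0W\ge z_c$, for the following reasons.

- If $z_c=1$, then (6) gives $\nu=0$, so $T\mid W$.
- If $z_c=2$, some $f_i$ has a simple zero at $c$ with $|f_i'(c)|=1$, and no other zero in $|X-c|<\beta_1$. Thus $|f_i|_{\beta_1}=\beta_1$, which is minimal by (6), and $\nu=1$. Each active $f_j$ has $f_j(c)\in\mathbb C$ and $|f_j(c)|<1$, so $f_j(c)=0$. Hence $T^2\mid W$.

If $\beta_1=0$, then $z_c=0$ and exactly one $f_j$ has a multiple zero at $c$. Its order $N(0)$ exceeds $\operatorname{ord}_cG$.

Now consider $(X-c)^{\operatorname{ord}_c(ZG)}\prod_\Sigma Y_\Sigma$, the product being over the sectors around $c$. We have shown that it has at most $N(\beta_1)$ zeros in $E_{\beta_1}$, and at most $N(\beta)-N(\beta^-)$ zeros on each larger circle. Add zeros until all these counts are equalities. Place them in sectors containing no zero of $f$, or at $c$ when the radius is $0$. Call the resulting monic polynomial $Y_c$.

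Put $Y=a\prod_cY_c$. Then $\deg Y=n$, $\|Y\|=L$ and $ZG\mid Y$.

For $m_c\ge2$, let $\beta_2>0$ be the least radius at which $f=f_1$ is active. For $\beta_2\le\beta<1$, the polynomials $Y$ and $f$ have equally many zeros in $E_\beta$. They also have the same norm at radius $1$. Hence
$$|Y|_\beta=|f|_\beta\qquad(\beta_2\le\beta\le1).\tag{8}$$

### Step 3. Values at critical points

We show that
$$|Y(\gamma)|\le|f(\gamma)|\qquad\text{whenever }f'(\gamma)=0.\tag{9}$$
By (D2), $\beta:=|\gamma-c|<1$ for some $c\in\mathbb C$ with $m_c\ne1$. If $m_c=0$, then $|f(\gamma)|=L$ and (9) holds. So let $m_c\ge2$.

If $\beta<\beta_2$, the open disc $|X-c|<\beta_2$ contains a critical point and at most one zero of $f$. By (D2) it contains no zero, and (9) follows from (8). The same argument applies if $\beta\ge\beta_2$ and the sector $\Sigma$ of $\gamma$ contains no zero of $f$.

Otherwise $\gamma$ lies in a gap $B\subset\Sigma$ of $f$, of radius $\rho<\beta$. The polynomials $Y$ and $f'$ have equally many zeros in each gap of $f$ in $\Sigma$, and no other zeros in $\Sigma$. Hence $|Y/f'|_B=|Y/f'|_\Sigma=\beta$, by (8) and (D2). This gives
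$$|Y|_B=(\beta/\rho)|f|_B.\tag{10}$$
By (4) we have $|Y(\gamma)|\le(\rho/\beta)|Y|_B$, which proves (9).

### Step 4. Two consequences of (2)

Let $B$ be a gap of $f$ containing $e\ge1$ critical points. Let $u$ be a multiple of $ZG$ with $\deg u<n$, $\|u\|=L$ and no zero in $B$. By (D1), the $e$ terms of (3) coming from $B$ have a sum of absolute value $|u/f|_B$. So (2) is contradicted if $|u/f|_B$ exceeds both $1$ and the absolute values of all other terms.

**(i)** *If a gap $B$ of $f$ lies in a sector of radius $\beta$, has radius $\rho<\beta$ and contains a critical point, then it contains a zero of $G$.*

Otherwise $Y_B=(f')_B$, and we take $u=Y/Y_B$. By (10), $|u/f|_B=(\beta/\rho)\rho^{-e}$. By (9), the other terms have absolute value at most $\rho^{-e}$. This is a contradiction.

**(ii)** *If $m_c\ge2$, then $|f|_\beta\ge\beta$ for all $\beta\in[\beta_2,1)$.*

Since $|f|_\beta/\beta$ increases in this range, it suffices to treat $\beta_2$. By (6) we may assume $z_c=0$.

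Suppose $|f|_{\beta_2}<\beta_2$, and put $E=E_{\beta_2}$. Then $|h_{1j}|_E>|f|_E$ for all $j\ne1$, so no such $j$ is active and $ZG$ has no zero in $E$. Choose a gap $B\subset E$ of $f$, of radius $\rho\le\beta_2$, containing $e\ge1$ critical points. Take
$$u=\frac{Y}{Y_E}\cdot\frac{(f')_E}{(f')_B}.$$
By (8) and (D2), $Y/Y_E$ and $f'/(f')_E$ have the same constant absolute value on $E$. Hence $|u/f|_B=\rho^{-1-e}$. The other critical points in $E$ contribute zero to (3). By (9), a critical point $\gamma\notin E$ contributes at most $|\gamma-c|^{-1-e}<\rho^{-1-e}$. This is again a contradiction.

### Step 5. Conclusion

Let $\alpha$ be a zero of $f$, with $\beta=|\alpha-c|<1$ and $c\in\mathbb C$.

If $\alpha$ is the only zero in an open disc $B$ of radius $\rho$, then $|f'(\alpha)|=|f|_B/\rho$. Together with (ii), this gives $|f'(\alpha)|\ge1$ when $m_c=1$, when $\beta<\beta_2$, and when $\alpha$ is alone in its sector.

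In the remaining case, the nearest other zero is at distance $\rho<\beta$. The closed disc of radius $\rho$ about $\alpha$ contains a critical point $\gamma$, and $|f(\gamma)|\le\rho|f'(\alpha)|$. By (i), some $f_j$ vanishes in the gap containing $\gamma$. Hence $|f(\gamma)|=|h_{1j}(\gamma)|\ge\beta^{\delta_c+1}$, and $|f'(\alpha)|>\beta^{\delta_c}$.

Thus $|f'(\alpha)|\ge1$ if $\delta_c=0$ or $\alpha=c$, and $|f'(\alpha)|>|\alpha-c|^{\delta_c}$ otherwise.

If $\delta_c>0$, then by (1) the first nonzero Taylor coefficient of $f$ at $c$ lies in $\mathbb C^\times$. Therefore $\prod_{0<|\alpha-c|<1}|\alpha-c|=1/L$. It follows that
$$|\Delta(f)|=L^{n-2}\prod_\alpha|f'(\alpha)|\ge L^{n-2-\delta},$$
with strict inequality if $\delta>0$. Since $n\ge3$ and $\delta\le n-2$, Proposition 4 follows. ∎

## 4. Vanishing of cohomology

Let $U\subset M$ be the open set where $\prod_i\Delta(f_i)\ne0$. Let $\mathcal L$ be the rank-one local system on $U$ defined by the square root of this product.

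**Proposition 5.** Suppose $\delta\le n-2$, and let $A$ be a slice of dimension $d$. Then $H_c^j(U\cap A,\mathcal L)=0$ for $j>d+1$. If $\Phi$ is empty, this holds for $j>d$.

*Proof.* We may assume $U\cap A\ne\emptyset$. Let $\iota:U\cap A\to A$ be the inclusion, and put $\mathcal F=R\iota_*\mathcal L$. As $\iota$ is affine, $\mathcal F[d]$ is perverse [BBD, 4.1.3]. Let $D=\{f\in A:\Delta(f)=0\}$.

*Local structure.* Let $\pi:\tilde A\to A$ be the finite cover parametrising orderings of the roots of every $f_i$. Then $\iota_!\mathcal L$ is the summand of $\pi_*\mathbb C$ on which $S_n^r$ acts by the product of the sign characters.

At a point over $f_i$, the differential of the map from roots to coefficients has image $\{u\in V:G_i\mid u\}$. If $f\notin\Phi$, the multiples of $Z$ in $V$ surject onto $\bigoplus_i\mathbb C[X]/(G_i)$, by the Chinese remainder theorem. So over $A\setminus\Phi$ the variety $\tilde A$ is smooth and $d\pi$ has image $T_f$.

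Verdier self-duality of $\pi_*\mathbb C[d]$ now gives $\mathcal F=\iota_!\mathcal L$ on $A\setminus\Phi$. By [KS, 5.4.4], the singular support $SS(\mathcal F)$ over such a point $f$ annihilates $T_f$.

In particular $\mathcal F|_D$ is supported on the finite set $\Phi$. The complex $\mathcal F[d]|_D$ has perverse degrees $\ge-1$ [BBD, 4.1.10]. So $\mathcal F|_D$ lies in degrees $\ge d-1$, and it vanishes if $\Phi=\emptyset$.

*Tameness.* Let $\langle\ ,\ \rangle$ be the standard Hermitian product on coefficients, linear in the first variable. We claim that the set of $f\in A\setminus D$ for which there is a real $\lambda\ge0$ with
$$\frac{d\Delta_f(u)}{\Delta(f)}+\lambda\frac{\langle u,f\rangle}{\langle f,f\rangle}=0\qquad\text{for all }u\in T_f\tag{11}$$
is bounded.

The condition is semialgebraic. If the claim fails, curve selection gives solutions $f(t),\lambda(t)$ for small real $t>0$, represented by convergent Laurent series, with $\operatorname{ord}_tf<0$. Greatest common divisors commute with specialisation for small $t$. Hence (11) holds over the field of convergent Laurent series, and by linearity for all $u\in T_f$ over $\mathbb K$.

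The vector $u=t\,df/dt$ lies in $T_f$, by (T). Substitute it in (11) and let $t\to0$. We find that $\lambda(t)$ has a finite limit $\lambda_0\ge0$ and that
$$\operatorname{ord}_t\Delta(f)=-\lambda_0\operatorname{ord}_tf\ge0.$$
Thus $|\lambda|\le1$ and $|\Delta(f)|\le1$ in $\mathbb K$. Since $|\langle f,f\rangle|=\|f\|^2$, equation (11) implies (2). This contradicts Proposition 4 and proves the claim.

*Morse theory.* Let $\mathbf B=\{f\in A:\langle f,f\rangle\le R\}$ with $R$ large. Its boundary is transverse to a Whitney stratification adapted to $\mathcal F$, and $H^*(U\cap A,\mathcal L)=H^*(\mathbf B,\mathcal F)$.

At a boundary point, $SS(\mathcal F\otimes\mathbb C_{\mathbf B})$ lies in $SS(\mathcal F)-\mathbb R_{\ge0}\,d\langle f,f\rangle$ [KS, 5.4.14]. If it contained $d|\Delta|$ at a boundary point outside $D$, the real part of (11) would hold there. Since $T_f$ is a complex vector space, (11) itself would hold, and the claim excludes this.

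Filter $\mathbf B$ by the sublevel sets of $|\Delta|$, starting from $\mathbf B\cap D$. By the microlocal Morse lemma [KS, 5.4.19 and 8.3.12], cohomology changes at only finitely many levels, and the boundary contributes nothing. The interior contributions are the vanishing-cycle complexes of $\mathcal F[d]$ for the functions $\Delta-z$ with $z\neq0$. These are perverse [KS, Exercise VIII.13 and 10.3.13].

Their supports are analytic and miss $\partial\mathbf B$. So the parts inside $\mathbf B$ are compact analytic sets, hence finite. A perverse sheaf with finite support lies in degree zero. Therefore
$$H^j(\mathbf B,\mathbf B\cap D;\mathcal F)=0\qquad(j\ne d).$$

Combining this with the description of $\mathcal F|_D$, we get $H^j(U\cap A,\mathcal L)=0$ for $j<d-1$, and for $j<d$ if $\Phi=\emptyset$. Poincaré duality finishes the proof. ∎

**Proposition 6.** The group $H_c^j(U,\mathcal L)$ vanishes in each of the following cases:

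(a) $\delta\le n-2$ and $j>n+\max(|S|,1)$;

(b) $j>n+\max(\delta,1)$;

(c) $\delta=0$, $\deg G\le n$ everywhere on $M$, and $j>n$.

*Proof.* If $S=\emptyset$, then $M$ is itself a slice. Proposition 5 then gives (c), and (a) in this case.

For (a), let $s=|S|\ge1$. Partition $U$ according to the numbers $z_c=1+\max_i\operatorname{ord}_cf_i\in\{1,2\}$ for $c\in S$. Map each piece to the space of residues modulo the corresponding $Z$.

The image has dimension at most $s$, because $z_c=2$ confines $f(c)$ to a finite set. The nonempty fibres are points or sets $U\cap A$ with $A$ a slice. By the Leray spectral sequence, a piece with some $z_c=2$ has no compactly supported cohomology above degree $2s+(n-s)=n+s$.

On the piece where all $z_c=1$, we have $d=n-s$. By (T), the locus $\deg G>n-s$ in the union of these slices has dimension at most $s-1$. So $\Phi$ is nonempty only over a set of dimension at most $s-1$. The cohomology of this piece therefore vanishes above degree
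$$\max\big(2s+d,\ 2(s-1)+d+1\big)=n+s.$$
Excision gives (a).

For (b), it remains to treat $\delta\ge n-1$, and it suffices to show that $H_c^{2n}=0$. This holds if $\mathcal L$ is nontrivial. The discriminant hypersurface in $M$ is irreducible, with general tangent hyperplane $\{u:u(c)=0\}$. If it were invariant under translation by $h$, it would be invariant under $\mathbb Ch$. Then $h(c)=0$ for general $c$, so $h=0$. Thus the $r$ translates are distinct, and $\mathcal L$ has monodromy $-1$ around each. ∎

## 5. Character sums

Let $\chi$ be the quadratic character of $\mathbb F_q$. For $l\ge1$ and a tuple $\mathbf y=(y_1,\dots,y_l)$ of polynomials of degree $<n$, define
$$C_q(\mathbf y)=q^{-n}\sum_{f\in M_n(\mathbb F_q)}\ \prod_{\omega\in\{0,1\}^l}\chi\big(\Delta(f+\omega\cdot\mathbf y)\big).$$
We apply §4 to the $2^l$ shifts $\omega\cdot\mathbf y$, writing $U_{\mathbf y}$ for $U$.

**Lemma 7.** For $1\le i\le n$, the set of $\mathbf y\in V^l$ such that $H_c^j(U_{\mathbf y},\mathcal L)\ne0$ for some $j\ge n+i$ has codimension at least $i$.

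*Proof.* The differences of the shifts are the polynomials $\epsilon\cdot\mathbf y$ with $0\ne\epsilon\in\{0,\pm1\}^l$. The locus where one of them is zero has codimension $n$, and we discard it.

We first show that the locus $\delta\ge i$ has codimension at least $i$. Take a general point of one of its components. For each $c$ with $\delta_c>0$, choose $\epsilon_c$ with $\operatorname{ord}_c(\epsilon_c\cdot\mathbf y)=\delta_c+1$.

Let $\mathbf u$ be a tangent vector. Then $\epsilon_c\cdot\mathbf u$, viewed as a form of degree $n-1$, vanishes to order at least $\delta_c$ at $c$. For finite $c$ this follows from (T). For $c=\infty$ it follows from the bound on the degree of $\epsilon_c\cdot\mathbf y$. Forms of degree $n-1$ realise arbitrary jets of total length at most $n$, so at least $i$ of these conditions are independent. By Proposition 6(b), this proves the lemma for $i\ge2$.

For $i=1$, by Proposition 6(c), it suffices to show that for general $\mathbf y$ we have $\deg G\le n$ for every $f$. We induct on $l$, the case $l=0$ being clear.

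Consider pairs $(f,\mathbf y)$ such that $\delta=0$, $\deg G>n$, and $(y_1,\dots,y_{l-1})$ satisfies the induction hypothesis. At a general point of a component of this set, tangent vectors $(u,\mathbf u)$ satisfy $G_\omega\mid u+\omega\cdot\mathbf u$ for all $\omega$.

These $\deg G$ linear conditions are independent. Indeed, setting $u_1=\dots=u_{l-1}=0$ leaves $u$ and $u+u_l$ arbitrary, and on each half $\omega_l=0,1$ of the cube the $G_\omega$ are coprime of total degree at most $n$. So the set of pairs has dimension less than $ln$ and does not dominate $V^l$. ∎

The family $(U_{\mathbf y},\mathcal L)$ is defined over $\mathbb Z[1/2]$. Its compactly supported $2$-adic cohomology sheaves are constructible, have bounded rank, and commute with base change. By comparison with complex cohomology, Lemma 7 therefore holds in all sufficiently large characteristics.

We now apply the trace formula and Deligne's theorem [De] that $H_c^j$ has weights at most $j$. We obtain closed subschemes
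$$\mathbb A^{ln}=X_0\supset X_1\supset\dots\supset X_n\supset X_{n+1}=\emptyset$$
depending only on $n$ and $l$. In large characteristic, $X_i$ has codimension at least $i$ and
$$|C_q(\mathbf y)|\ll q^{-(n-i)/2}\qquad\big(\mathbf y\notin X_{i+1}(\mathbb F_q)\big).\tag{12}$$

**Proof of Theorem 3.** Pellet's formula states that $\mu(f)=(-1)^n\chi(\Delta(f))$.

The hypothesis of (a) is a constructible condition giving $S=\emptyset$ and $\delta\le n-2$. So (a) follows from Proposition 6(a) by the same specialisation argument.

For (b), take $l=r-1$. By (12),
$$\|\mu\|_{U^r}^{2^r}=q^{-ln}\sum_{\mathbf y}|C_q(\mathbf y)|^2\ll\sum_{i=0}^nq^{-i}q^{-(n-i)}\ll q^{-n}.$$
The terms with $y_1=0$ already contribute $\gg q^{-n}$. ∎

From now on $|\cdot|$ is the ordinary absolute value, or the maximum norm on vectors. By the Schwartz–Zippel bound, $X_i$ has $O(K^{ln-i})$ points in any product of $ln$ subsets of $\mathbb F_p$ of size $O(K)$. Hence, for $1\le K\ll p^{1/2}$ and integers $a_j$ prime to $p$,
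$$\sum_{\substack{\mathbf y\in(\mathbb Z^n)^l\\|\mathbf y|\le K}}|C_p(a_1y_1,\dots,a_ly_l)|\ll\sum_{i=0}^nK^{ln-i}p^{-(n-i)/2}\ll K^{(l-1)n}.\tag{13}$$

## 6. The sieve

Identify $x\in\mathbb Z^n$ with a monic polynomial. For odd $q$, let $F_q(x)$ be the Jacobi symbol $\big(\frac{\Delta(x)}q\big)$. Fix a smooth compactly supported $w\ge0$ with $w\ge1$ on $[-1,1]^n$.

**Lemma 8.** Let $k\ge0$ and $K\ge1$. Let $q_1,\dots,q_k\ll H/K$ be odd positive integers. Let $p\ne p'$ be large primes dividing no $q_i$, with $K^2\ll p,p'\ll H/K$. Then
$$\mathcal S:=H^{-n}\sum_xw(x/H)F_{q_1\cdots q_kpp'}(x)\ll K^{-n/2^k}.$$

*Proof.* Suppose that $a(x)$ is periodic modulo $q\ll H/K$ and bounded by $1$, and that $b(x)$ is real and supported in $|x|\ll H$. Average over the shifts $x\mapsto x+qy$ with $y\in[1,K]^n$ and apply Cauchy–Schwarz. This gives
$$\Big|H^{-n}\sum_xa(x)b(x)\Big|^2\ll K^{-n}\sum_{|y|\le K}\Big|H^{-n}\sum_xb(x)b(x+qy)\Big|.$$
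Apply this successively to $q_1,\dots,q_k$, with Cauchy–Schwarz on the outer averages. We obtain
$$|\mathcal S|^{2^k}\ll K^{-kn}\sum_{|\mathbf y|\le K}\Big|H^{-n}\sum_xw_{\mathbf y}(x/H)E_p(x)E_{p'}(x)\Big|.\tag{14}$$
Here $E_p(x)=\prod_{\omega\in\{0,1\}^k}F_p\big(x+\sum_i\omega_iq_iy_i\big)$. The weight $w_{\mathbf y}$ is a product of translates of $w$, so its support and derivatives are uniformly bounded.

Let $\widehat E_p$ denote the normalised Fourier coefficients modulo $p$. By Poisson summation, the inner expression in (14) is at most
$$\sum_{\xi\in\mathbb Z^n}\Big|\widehat{w_{\mathbf y}}\Big(\frac{H\xi}{pp'}\Big)\Big|\,\big|\widehat E_p(\overline{p'}\xi)\big|\,\big|\widehat E_{p'}(\overline p\xi)\big|,$$
where bars denote modular inverses. Bound the product of the last two factors by the sum of their squares. By symmetry it suffices to treat the first square.

Put $\psi(v)=(\sin\pi v/\pi v)^2$ and $\Psi(v)=\prod_{j=1}^n\big(\psi(v_j)+\psi(v_j+\tfrac12)\big)$. Then $\Psi(v)\asymp\prod_j(1+v_j^2)^{-1}$, and $\widehat\Psi$ is bounded and supported in $[-1,1]^n$. Since $H/p'\gg K$, we have $|\widehat{w_{\mathbf y}}(H\xi/pp')|\ll\Psi(K\xi/p)$.

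The function $|\widehat E_p|^2$ is the normalised Fourier transform of $z\mapsto C_p(q_1y_1,\dots,q_ky_k,z)$. A second Poisson summation therefore gives
$$\sum_\xi\Psi(K\xi/p)\big|\widehat E_p(\overline{p'}\xi)\big|^2\ll K^{-n}\sum_{|z|\le K}\big|C_p(q_1y_1,\dots,q_ky_k,p'z)\big|.$$
Insert this in (14) and apply (13) with $l=k+1$. The result is $|\mathcal S|^{2^k}\ll K^{-n}$. ∎

**Proof of Theorem 1.** We may assume that $H$ is large. Put
$$b=(k+2)2^k,\qquad K=H^{b/(2n+b)},\qquad P=(H/K)^{1/2}.$$
The hypothesis $n\ge b$ gives $K\le H^{1/3}\le P$. Moreover,
$$P^{k+2}=K^{n/2^k}=H^\sigma.$$

Let $\mathcal P_0$ be the set of primes in $(P^2,2P^2]$. For $1\le i\le k$, let $\mathcal P_i$ be the set of primes in $(2^iP,2^{i+1}P]$. These sets are disjoint.

If $|x|\le H$ and $\Delta(x)$ is a nonzero square, then $F_p(x)=1$ for all but $O(1)$ of these primes. Hence
$$Q_n(H)\ll\sum_xw(x/H)\prod_{i=0}^k\Big(\frac1{|\mathcal P_i|}\sum_{p\in\mathcal P_i}F_p(x)\Big)^2\le\sum_xw(x/H)\prod_{i=0}^k\Big(\frac1{|\mathcal P_i|}+\frac1{|\mathcal P_i|^2}\sum_{\substack{p,p'\in\mathcal P_i\\p\ne p'}}F_{pp'}(x)\Big).$$
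Expand the product, and let $I$ be the set of indices at which the second summand is chosen. The coefficients attached to each $I$ have sum at most $1$.

- If $I=\emptyset$, the contribution is $\ll H^nP^{-(k+2)}(\log H)^{k+1}$.
- If $0\in I$, apply Lemma 8 with $p,p'\in\mathcal P_0$ and at most $k$ other moduli. The contribution is $\ll H^nK^{-n/2^k}$.
- If $I\ne\emptyset$ and $0\notin I$, take $p,p'$ from one $\mathcal P_i$ with $i\in I$. At most $k-1$ other moduli remain. Since $K\le P$, Lemma 8 applies with $K^{1/2}$ in place of $K$. The contribution is again $\ll H^nK^{-n/2^k}$.

Every contribution is $\ll H^{n-\sigma}(\log H)^{k+1}$. ∎

## 7. Proof of Corollary 2

Let $n\ge7$. Theorem 1 with $k=1$ shows that the polynomials with group $A_n$ number $O(H^{n-21/20}\log^2H)$. The other proper transitive groups are covered by published bounds.

- Imprimitive groups contribute $O(H^{n/2+2})$, by Widmer [Wi]; see also [Bh, §1].
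- Primitive groups other than $A_n$ and $S_n$ contribute $O(H^{7.06})$ for $n=9$, and $O(H^{n-2})$ for $n\ge10$ [Bh, Corollary 3 and the discussion preceding it].
- For $n=7,8$, proper transitive subgroups of $A_n$ contribute $O(H^{n-1.09})$ [CD2, Theorem 1.12].
- The remaining groups are $D_7$ and $\mathrm{AGL}_1(\mathbb F_7)$ in degree $7$, and $\mathrm{PGL}_2(\mathbb F_7)$ in degree $8$. In each, the least value of $n-\#\{\text{cycles of }g\}$ over $g\ne1$ is $3$. Thus [Bh, Theorem 2] applies with $\operatorname{ind}(G)=3$ and Schmidt's exponent $a(G)=(n+2)/4$, and gives $O(H^{n-4/3})$.

Summing these bounds proves the corollary. ∎
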